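# Choked transonic flows in arbitrary two-dimensional de Laval nozzles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove existence for the direct problem of the de Laval nozzle, for steady planar potential flow with adiabatic exponent $1<\gamma<2$. The walls are arbitrary Lipschitz graphs that are parallel outside a bounded set. Every such nozzle with a throat carries a choked entropy solution: it is subsonic far upstream, supersonic far downstream, and its mass flux is found as part of the solution. Every smaller flux is carried by a flow that is subsonic at both ends. We also construct subsonic–supersonic–subsonic flows. No smallness, convexity or symmetry is assumed.

## 1. Introduction

Steady transonic flow is governed by nonlinear equations of mixed type, and the de Laval nozzle is one of its oldest boundary value problems. Hydraulic theory [CF] predicts what happens as the pressure behind a convergent-divergent nozzle is lowered. The mass flux grows until the nozzle *chokes*. After that, the gas either leaves at supersonic speed or returns to subsonic speed through a shock. The *direct problem* is to obtain such flows from the multidimensional equations in a given nozzle; see [Be, Ku].

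We study it for the potential flow equation
$$
\operatorname{div}\big(\varrho(|\nabla\varphi|)\nabla\varphi\big)=0,\qquad \varrho(q)=(1-q^2)^{\frac1{\gamma-1}},\qquad 1<\gamma<2. \tag{1.1}
$$
The stagnation density and the limit speed are normalized to $1$. The equation is elliptic for $q<c_*$ and hyperbolic for $q>c_*$, where $c_*^2=\frac{\gamma-1}{\gamma+1}$. A *de Laval nozzle* is a domain
$$
\Omega=\{x\in\mathbb R^2: f_1(x_1)<x_2<f_2(x_1)\}, \tag{1.2}
$$
where $f_1,f_2$ are Lipschitz and are constant on $(-\infty,-R]$ and on $[R,\infty)$. Its end widths $A_\pm$ and its throat width $A_0=\min(f_2-f_1)$ satisfy $0<A_0<A_\pm$.

**Theorem 1.1.** *For every de Laval nozzle there is $J^*>0$ such that (1.1), with the slip condition on the walls, has the following entropy solutions.*

1. *A flow of mass flux $J^*$ that tends to a uniform subsonic state upstream and to a uniform supersonic state downstream.*
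2. *For each $J\in(0,J^*)$, a flow of mass flux $J$ that tends to uniform subsonic states at both ends.*
3. *Flows that are subsonic at both ends and are, in the mean, supersonic on an arbitrarily long part of the outlet duct. On the scale of that part, they return to subsonic speed through one normal shock.*

The precise statement is Theorem 3.2.

For nozzles of general shape, the published theory known to us stops at the sonic speed. Xie and Xin [XX] constructed subsonic flows below a critical flux, and subsonic-sonic flows as their limits; see also [CDSW]. The transonic results are perturbative or require special walls. Kuz'min [Ku] perturbs a given accelerating flow. Wang and Xin [WX] construct smooth transonic flows near a sufficiently flat throat; see [QWZ] for a recent account. Weng and Xin [WeX] treat a quasi two-dimensional model.

Our starting point is the work of Bae, Duan and Xie [BDX]. They let an electric field play the role of the throat and prove structural stability of one-dimensional transonic Euler–Poisson flows. Their stated aim is a flow that crosses the sonic speed and then a shock, eventually in a de Laval nozzle. Theorem 1.1 uses no background solution and no small parameter. Weak solutions are natural in this generality, since smooth transonic flows can be destroyed by $C^1$-small changes of the wall [WX].

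We use the vanishing viscosity program of Morawetz [M1, M2]. Her compactness theorem assumes that the approximate flows avoid stagnation and vacuum and have bounded flow angles. Chen, Slemrod and Wang [CSW] addressed vacuum, and Chen, Giron and Schulz [CGS] proved existence of supersonic flows for $\gamma=3$. These theorems do not apply here, so we prove the compactness we need. Our viscous system is a variant of that of Gamba and Morawetz [GM].

Compactness alone does not produce a choked flow. The flux cannot be prescribed, and a limit could be subsonic, at rest, or empty. We impose the *critical density* at a remote entrance and the *critical normal velocity* at a remote exit. Both conditions are lost in boundary layers. What survives are two bounds on the entropy flux through the equipotential lines. These bounds force a positive mass flux, and they select the subsonic state upstream and the supersonic state downstream.

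We do not prove uniqueness, regularity of the sonic set, or absence of vacuum. The states at infinity are attained in the mean.

Section 2 contains the compactness result. Section 3 restates Theorem 1.1, and Section 4 proves it.

## 2. Compactness of viscous potential flows

### 2.1. Main proposition

Put $\kappa=\frac1{\gamma-1}>1$, $u^\perp=(-u_2,u_1)$ and $Z\wedge Z'=Z_1Z_2'-Z_2Z_1'$. For $u=\nabla\varphi\ne0$ write
$$u=q(\cos\theta,\sin\theta),\qquad l=\ln q,\qquad w=l+i\theta .$$
Then
$$
u\cdot\nabla\theta=u^\perp\cdot\nabla l,\qquad \operatorname{div}u=u\cdot\nabla l+u^\perp\cdot\nabla\theta. \tag{2.1}
$$
The Mach number is given by $M^2=-\frac{d\ln\varrho}{dl}=\frac{2\kappa q^2}{1-q^2}$. The viscous system is
$$
\operatorname{div}(\rho u)=0,\qquad \varepsilon\operatorname{div}u=\frac{q^2}{1+q^2}\,\beta,\qquad \beta:=q^2+\rho^{\gamma-1}-1. \tag{2.2}
$$

For $0<\rho<1$ define
$$
\hat l(\rho)=\tfrac12\ln(1-\rho^{\gamma-1}),\qquad \Lambda(\rho)=\rho\int_\rho^1\hat l(r)\,r^{-2}\,dr .
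$$
Then $\beta=e^{2l}-e^{2\hat l}$ and $\Lambda-\rho\Lambda'=\hat l$. The function $\Lambda$ is convex and continuous on $[0,1]$, and it vanishes at both ends. By (2.1) and (2.2),
$$
\mathcal Q:=(l-1-\Lambda(\rho))u+\theta u^\perp\quad\text{satisfies}\quad \operatorname{div}\mathcal Q=D:=(l-\hat l)\operatorname{div}u\ge0. \tag{2.3}
$$
Set $\mathcal D=D+\varepsilon(|\nabla l|^2+|\nabla\theta|^2)$. If $q\le K$, then $|\beta|\le C|l-\hat l|$, so
$$
q^2\beta^2\le C\varepsilon D,\qquad q|\beta||\nabla\theta|\le C\mathcal D. \tag{2.4}
$$

Let $Q_*$ denote $\mathcal Q$ with $\rho=\varrho(q)$. This is the standard convex entropy of potential flow [OHW, CSW, CGS]. It is not periodic in $\theta$, so we impose its inequality where the angle is unambiguous, and we add a condition at jumps.

**Definition 2.1.** A locally Lipschitz function $\varphi$ with $|\nabla\varphi|\le1$ is an *entropy solution* if the following hold.

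- **(E1)** Equation (1.1) holds in distributions.
- **(E2)** $\operatorname{div}Q_*\ge0$ in every disc on which $u\cdot\mathbf e\ge c$ for some unit vector $\mathbf e$ and some $c>0$. Here $\theta$ is measured from $\mathbf e$, with $|\theta|<\pi/2$.
- **(E3)** At $\mathcal H^1$-almost every approximate jump point of $u$ through which mass flows, the density increases in the direction of the flow.

**Condition 2.2.** The set $O$ is a bounded simply connected domain, $\varepsilon_k\to0$, and $(\varphi_k,\rho_k)\in C^2\times W^{1,\infty}_{\rm loc}$ solves (2.2) in $O$ with $\varepsilon=\varepsilon_k$. Moreover:

1. $0<q_k\le K$ and $0<\rho_k<1$;
2. $\varphi_k+i\psi_k$ is injective, where $\nabla\psi_k=\rho_ku_k^\perp$;
3. $\sup_k\int_O\mathcal D_k<\infty$.

This condition is unaffected by rotations, or by adding multiples of $2\pi$ to $\theta_k$. The rescaling $r^{-1}\varphi(rx)$ divides both $\varepsilon$ and $\int\mathcal D$ by $r$.

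**Proposition 2.3.** *Under Condition 2.2, a subsequence of $u_k$ converges a.e. to the gradient $u$ of an entropy solution, and $\rho_k\to\varrho(|u|)$ a.e. on $\{u\ne0\}$.*

We shall use an explicit form of $\mathcal Q_1$. If $u_1>0$, $|\theta|<\pi/2$ and $\rho u_1=j$, then
$$
\mathcal Q_1=\Psi(u_1,u_2;j):=u_1\big(l-1-\Lambda(j/u_1)\big)-\theta u_2 ,
$$
and differentiation gives
$$
\partial_{u_1}\Psi=l-\hat l(j/u_1),\qquad \partial_{u_2}\Psi=-\theta. \tag{2.5}
$$
The first derivative has the sign of $u_1^2+u_2^2+(j/u_1)^{\gamma-1}-1$, which is strictly convex in $u_1$. Hence
$$
\Psi\ \text{decreases strictly in }u_1\text{ between two roots of }\varrho(q)u_1=j>0. \tag{2.6}
$$

### 2.2. Entropy fields

Following Morawetz, associate with a function $H(l,\theta)$ the field $Q[H]=H_lu-H_\theta u^\perp$. By (2.1),
$$
\operatorname{div}Q[H]=a\operatorname{div}u-b\,u\cdot\nabla l,\qquad a:=H_l-H_{\theta\theta},\quad b:=-H_{ll}-H_{\theta\theta}.
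$$
We call $H$ a *generator* if $b=M^2a$ for $l<0$.

For a generator, put $B=\int_{-\infty}^l b\,dl$ and $[X]=X(l,\theta)-X(\hat l,\theta)$. The continuity equation reads $\operatorname{div}u=M^2(\hat l)\,u\cdot\nabla\hat l$. Therefore $a(\hat l,\theta)\operatorname{div}u=b(\hat l,\theta)\,u\cdot\nabla\hat l$. Subtracting, we obtain
$$
\operatorname{div}\big(Q[H]+[B]u\big)=[a+B]\operatorname{div}u+[B_\theta]\,u\cdot\nabla\theta,\qquad \partial_l(a+B)=-(H+H_l)_{\theta\theta}. \tag{2.7}
$$

The function $F(l)e^{i\xi\theta}$ is a generator when
$$
F''+M^2F'=\xi^2(1-M^2)F. \tag{2.8}
$$
For $\operatorname{Re}\xi>-1$ we take Chaplygin's solution $F_\xi=q^\xi Y_\xi(q^2)$, where
$$
Y_\xi={}_2F_1(\alpha_1,\alpha_2;\xi+1;\cdot),\qquad \alpha_1+\alpha_2=\xi-\kappa,\quad \alpha_1\alpha_2=-\tfrac\kappa2\xi(\xi+1).
$$
The $m$-th Taylor coefficient of $Y_\xi$ is $O(m^{-\kappa-2})$, locally uniformly in $\xi$. Since $\kappa>1$, the map $\xi\mapsto Y_\xi\in C^2[0,1]$ is holomorphic, and $Y_0=1$. Beyond $1$ we extend $Y_\xi$ by its second-order Taylor polynomial. Define
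$$
Q_\xi:=Q[\xi^{-1}F_\xi e^{i\xi\theta}]=e^{i\xi\theta}\big(\xi^{-1}F_\xi'u-iF_\xi u^\perp\big)=:e^{\xi w}R_\xi(u).
$$
Then $R_\xi$ is holomorphic for $\operatorname{Re}\xi>-1$, and $|R_\xi|\le Cq$ locally uniformly in $\xi$. By (2.8), $Q_0=\varrho u-iu^\perp$ for $q\le1$. As $M\to\infty$ at vacuum while $F_\xi''$ stays bounded, $F_\xi'=-\xi^2F_\xi$ there. Thus
$$
Q_\xi=-Y_\xi(1)e^{i\xi\theta}(\xi u+iu^\perp)\quad\text{for }q=1. \tag{2.9}
$$

Let $\xi$ range over a compact subset of $(0,\infty)$. Then $|\partial_l(a+B)|\le C$ and $|b|+|b_\theta|\le Cq^2$. By (2.4), the right side of (2.7) is bounded by $C\mathcal D$, and $[B]u\to0$ in $L^2$.

We can therefore apply the div–curl lemma together with Murat's lemma [Mu, Ta], in the following form. Let two bounded sequences of fields converge weakly-$*$. Suppose that each divergence is the sum of a bounded sequence in $L^1$ and a null sequence in $H^{-1}$. Then the wedge products converge to the wedge product of the limits.

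### 2.3. Reduction of Young measures

Angle brackets denote integration against $\nu$. The use of exponential entropies below goes back to DiPerna [Di] and Morawetz [M1, M2]. We allow mass less than one, to account for stagnation and for angles that escape to infinity.

**Lemma 2.4.** *Let $\nu$ be a positive measure of mass at most one on $\{\operatorname{Re}w\le0\}$. Suppose that*
$$
\langle Z\wedge Z'\rangle=\langle Z\rangle\wedge\langle Z'\rangle \tag{2.10}
$$
*for all $Z,Z'\in\{Q_\xi,\overline{Q_\xi}:\xi>0\}$. Then $\nu$ is zero or a unit point mass.*

*Proof.* Assume $\nu\neq0$. Identity (2.10) extends to the closed span $\mathcal E$ of these fields in $L^2(\nu)$.

**Step 1.** *We show that $\langle q^2e^{2\lambda|\theta|}\rangle<\infty$ for every $\lambda\ge0$.*

Call $\lambda$ good if this holds. Zero is good. If $\lambda$ is good, analytic continuation and dominated convergence give $Q_\xi\in\mathcal E$ for $\operatorname{Re}\xi\ge0$, $|\operatorname{Im}\xi|\le\lambda$. Suppose that the supremum $\lambda^*$ of the good numbers is finite.

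Put $\mathfrak h(Z)=\frac1{2i}Z\wedge\bar Z$. For $\xi=\sigma-i\lambda$,
$$
\mathfrak h(Q_\xi)=q^2e^{2\lambda\theta}\operatorname{Re}\big(\xi^{-1}F_\xi'\overline{F_\xi}\big).
$$
For $\sigma=0$ the last factor is a Wronskian and equals $\varrho$. At $q=1$ it equals $-\sigma|Y_\xi(1)|^2$. The zeros of $\xi\mapsto Y_\xi(1)$ are isolated, so we can fix $\sigma>0$ with $Y_{\sigma-i\lambda^*}(1)\ne0$. For a large constant $A$ and all $\lambda$ near $\lambda^*$ we then have
$$
A\,\mathfrak h(Q_{-i\lambda})-\mathfrak h(Q_{\sigma-i\lambda})\ge c\,q^2e^{2\lambda\theta}\qquad(0<q\le1). \tag{2.11}
$$

For small $\delta>0$, let
$$
\phi_N(w)=\big(1-\tfrac i3(z-1)\big)^N=\sum_{j=0}^Nc_je^{j\delta w/N},\qquad z=e^{\delta w/N}.
$$
Since $|z|\le1$, we have $|z^j\partial_z^j\phi_N|\le N(N-1)\cdots(N-j+1)|\phi_N|$. The operator $(z\partial_z)^m$ is a combination of the $z^j\partial_z^j$ with nonnegative coefficients. Comparison with $z^N$ therefore gives $|\partial_w^m\phi_N|\le\delta^m|\phi_N|$.

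Expand $R_\xi$ in its Taylor series at $\xi_0\in\{-i\lambda,\sigma-i\lambda\}$. This yields
$$
\sum_jc_jQ_{\xi_0+j\delta/N}=e^{\xi_0w}\sum_m\frac{\partial_\xi^mR_{\xi_0}}{m!}\,\partial_w^m\phi_N=\phi_N\big(Q_{\xi_0}+O(\delta)\,qe^{\lambda\theta}\big),
$$
uniformly in $N$ and in $\lambda$ near $\lambda^*$. Fix $\delta$ small, and then a good $\lambda>\lambda^*-\delta/3$ near $\lambda^*$. Apply (2.10) to these two sums and their conjugates, and use (2.11). For $T_N=qe^{\lambda\theta}|\phi_N|$ we get
$$
\langle T_N^2\rangle\le C\langle T_N\rangle^2<\infty .
$$

Choose a compact set $E$ with $C\nu(E^c)\le\frac14$. By the Cauchy–Schwarz inequality, $\langle T_N^2\rangle\le4C\sup_ET_N^2$. Now $|\phi_N|\to e^{\delta\theta/3}$ locally uniformly, so Fatou's lemma gives $\langle q^2e^{2(\lambda+\delta/3)\theta}\rangle<\infty$. The same argument applies with $-\theta$ in place of $\theta$. This contradicts the definition of $\lambda^*$.

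**Step 2.** *Two families of real generators.*

Define $s\in(-\infty,s_1]$ by $ds=\varrho\,dl$, with $s=0$ at $q=c_*$. Put $\mu=(M^2-1)/\varrho^2$. Then $d\mu/dl=(\gamma+1)M^4/\varrho^2>0$, and $\mu$ increases from $-1$ to $\infty$. The Prandtl–Meyer function $\tau(s)=\int_0^{\max(s,0)}\sqrt\mu\,ds$ is bounded.

For $\xi=\mp i\lambda$ with $\lambda\ge1$, equation (2.8) becomes
$$F_{ss}=\lambda^2\mu F .$$
Its real solutions are spanned by the real and imaginary parts of $F_\xi$. By Step 1, $Q[e^{\pm\lambda\theta}F]\in\mathcal E$ for every solution $F$. The same holds for $\lambda$-derivatives of smooth families of such fields, because $q(1+|w|)e^{\lambda|\theta|}\in L^2(\nu)$. A dot denotes $\partial_\lambda$.

Let $F$ be the solution with $F(0)=1$ and $F_s(0)=0$. Let $G$ be the solution equal to $F\int_s^{s_1}F^{-2}$ for $s\ge0$. Then $F_sG-FG_s=1$.

For $s\ge0$, the function $y=F_s/F$ solves $y_s=\lambda^2\mu-y^2$. Since $\mu$ increases, $0\le y\le\lambda\sqrt\mu$. Next, $\dot y$ solves $\dot y_s+2y\dot y=2\lambda\mu$, and $2y/\lambda$ is a supersolution. So $0\le\dot y\le2y/\lambda$. Since $F_s$ increases, we also have $F_sG\le1$. It follows that
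$$
|\dot F|\le CF,\quad |\dot F_s|\le CF_s,\quad |\dot G|\le CG,\quad G+|G_s|+|\dot G_s|\le C/F\qquad(s\ge0). \tag{2.12}
$$
Moreover $\int_0^s(\mu-y^2/\lambda^2)=y/\lambda^2\to0$ as $\lambda\to\infty$. Hence
$$
\lambda^{-1}\ln F\to\tau,\qquad \lambda^{-1}\ln G\to-\tau\qquad\text{locally uniformly on }[0,s_1). \tag{2.13}
$$

For $s\le0$, consider any solution $Y$ with bounded Cauchy data at $0$. Both $Y$ and $Y_s$ are bounded on $[-1/\lambda,0]$, and $Y^2+Y_s^2/(\lambda^2|\mu|)$ is nondecreasing in $s$. So $|Y|\le C$ and $|Y_s|\le C\lambda$. By variation of constants, $F,G,\dot F,\dot G$ and their $s$-derivatives are $O(\lambda^2(1+|s|))$ for $s\le0$.

**Step 3.** *Comparison of two points of the support.*

Let $Z_i=Q[H_i]\in\mathcal E$, where
$$
H_1=e^{\lambda\theta}F,\qquad H_2=\dot H_1-e^{\lambda\theta}G,\qquad H_3=e^{-\lambda\theta}G,\qquad H_4=-\dot H_3 .
$$
Put $\omega_{ij}=\langle Z_i\wedge Z_j\rangle$. By (2.10), these are the wedge products of four vectors in a plane. They therefore satisfy Plücker's identity
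$$
\omega_{12}\omega_{34}=\omega_{13}\omega_{24}-\omega_{14}\omega_{23}. \tag{2.14}
$$
We have $Z_i\wedge Z_j=\varrho q^2(H_{i,\theta}H_{j,s}-H_{i,s}H_{j,\theta})$. For $i\le2<j$ the exponentials cancel, and Step 2 bounds this expression by $C\lambda^5q^2(1+|w|)^2$. Thus $|\omega_{12}\omega_{34}|\le C\lambda^{10}$.

On the other hand,
$$
Z_1\wedge Z_2=\varrho q^2e^{2\lambda\theta}(P[F]+\lambda),\qquad Z_3\wedge Z_4=\varrho q^2e^{-2\lambda\theta}P[G],
$$
where $P[F]=\lambda(F\dot F_s-F_s\dot F)-FF_s$. Differentiation gives
$$
P[F]_s=\lambda^2\mu F^2-F_s^2,\qquad P[F]_{ss}=\lambda^2\mu_sF^2\ge0,
$$
and likewise for $G$. At $s=0$ we have $P[F]=P[F]_s=0$. As $s\to s_1$, we have $P[G]\to0$ by (2.12). Also $\mu G^2\to0$, because $\mu=O((1-q)^{-2\kappa-1})$ and $G=O((1-q)^{\kappa+1})$. Consequently,
$$
P[F]=\lambda^2\int_0^s(s-t)\mu_sF^2\,dt\ge0,\qquad P[G]\ge\lambda^2\int_s^{s_1}(t-s)\mu_sG^2\,dt .
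$$

Take $(s,\theta)$ and $(s',\theta')$ in the support of $\nu$, with $s'<s_1$. Integrating over small neighborhoods of these points and using (2.13), we find
$$
\liminf_{\lambda\to\infty}\frac{\ln\omega_{12}}{2\lambda}\ge\theta+\tau(s),\qquad \liminf_{\lambda\to\infty}\frac{\ln\omega_{34}}{2\lambda}\ge-\theta'-\tau(s').
$$
The first bound also holds when $s=s_1$. Indeed, for $0<s_0<s$,
$$\varrho P[F]\ge\lambda^2F(s_0)^2\,\varrho\int_{s_0}^s(\mu-\mu(s_0))\,ds,$$
and $\varrho\int_{s_0}^s\mu\,ds\to1$ at vacuum.

The polynomial bound now gives $\theta+\tau(s)\le\theta'+\tau(s')$. Repeating the argument with $-\theta$, we obtain
$$
|\theta-\theta'|\le\tau(s')-\tau(s). \tag{2.15}
$$

**Step 4.** Suppose that the support contains a point with $q<1$. By (2.15), $\theta$ and $\tau$ are constant on the support. So the support is one supersonic point, or it lies in a radial segment on which $q\le c_*$. Identity (2.10) for $Q_0$ and $\overline{Q_0}$ becomes $\langle\varrho q^2\rangle=\langle\varrho q\rangle\langle q\rangle$. Since $\varrho q$ increases strictly on $(0,c_*]$, Chebyshev's inequality shows in both cases that $\nu$ is a unit point mass.

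Suppose instead that $q=1$ on the support. We have $Y_{\mp i\lambda}(1)\ne0$, since $F(s_1)\geq1$. By (2.9), the fields $N_\lambda=e^{\lambda\theta}(\lambda u-u^\perp)$ with $|\lambda|\ge1$ belong to $\mathcal E$. They satisfy
$$N_\lambda\wedge N_{\lambda'}=(\lambda'-\lambda)e^{(\lambda+\lambda')\theta}.$$
Identity (2.14) for the indices $\lambda,\lambda+1,-\lambda,-\lambda-1$ gives $\langle e^{(2\lambda+1)\theta}\rangle\langle e^{-(2\lambda+1)\theta}\rangle\le C\lambda^2$. Hence $\nu$ is a point mass, and (2.10) shows that its mass is one. ∎

### 2.4. Proof of Proposition 2.3

To exclude the alternative $\nu=0$ we use injectivity, through the secant map of Hopf's Umlaufsatz.

**Lemma 2.5.** *Let $(\varphi,\rho)$ be one of the flows in Condition 2.2. Let $S$ be compact and convex, with $S+[0,r]\mathbf e_1\subset O$. Assume that $\varphi(x+r\mathbf e_1)>\varphi(x)$ on $S$. For $c>0$, put*
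$$
E=\{x\in S:\varphi(x+t\mathbf e_1)-\varphi(x)\ge ct\ \text{ for }0\le t\le r\}.
$$
*Then $q\ge c$ on $E$, and there is one integer $m$ such that $|\theta-2\pi m|<\pi/2$ on $E$.*

*Proof.* The function $\Gamma(x,t)=\int_0^1\partial_1(\varphi+i\psi)(x+\sigma t\mathbf e_1)\,d\sigma$ is continuous on $S\times[0,r]$. It has no zeros, by injectivity and because $\operatorname{Re}(\Gamma(x,0)e^{i\theta})=q(\cos^2\theta+\rho\sin^2\theta)>0$. So it has a continuous argument $\alpha$ with $|\alpha(x,0)+\theta(x)|<\pi/2$.

We have $\operatorname{Re}\Gamma>0$ on the connected set $(S\times\{r\})\cup(E\times[0,r])$. Hence $|\alpha+2\pi m|<\pi/2$ there, for a single integer $m$. Finally, $q\cos\theta\ge c$ on $E$, and the claim follows. ∎

**Step 1.** After adding constants and passing to a subsequence, $\varphi_k\to\varphi$ locally uniformly, and $u_k$ generates a Young measure $\tilde\nu_x$. By (2.4), $q_k\beta_k\to0$ in $L^2$. Hence $\tilde\nu_x$ is supported in $\{q\le1\}$.

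Consider a.e. point with $\nabla\varphi(x)=0$. The div–curl lemma for $\rho_ku_k$ and $u_k^\perp$ gives $\langle\varrho q^2\rangle=0$. So $\tilde\nu_x$ is carried by the origin and the unit circle.

We treat the circle with a trigonometric entropy, in the spirit of [DKMO]. The field $Q_2$ is a continuous function of $u$ and vanishes at $u=0$. On the circle, (2.9) gives
$$
Q_2=-\tfrac12Y_2(1)\big(3e^{i\theta}(1,i)+e^{3i\theta}(1,-i)\big).
$$
For $\xi=2$ we have $\alpha_1,\alpha_2<3$, so $Y_2(1)>0$ by Gauss's formula. Since $\langle u\rangle=0$, we get $\mathfrak h(\langle Q_2\rangle)\ge0$. But $\mathfrak h(Q_2)=-2Y_2(1)^2$ on the circle. By (2.10), $\tilde\nu_x=\delta_0$.

**Step 2.** Let $N$ be the set where $\nabla\varphi\ne0$ and $\tilde\nu_x$ is not a point mass. Suppose $|N|>0$. After a rigid motion, $0$ is a density point of $N$ at which $\varphi$ is differentiable, with $\varphi(0)=0$ and $\nabla\varphi(0)=4c\,\mathbf e_1$, $c>0$.

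Let $S=[0,r]^2$. For small $r$ and large $k$, we have $|\varphi_k-4cx_1|\le cr/2$ on $[0,2r]\times[0,r]$. For fixed $x_2$, consider
$$
x_1\longmapsto\min_{x_1\le t\le2r}\big(\varphi_k(t,x_2)-ct\big).
$$
This function increases by at least $2cr$ on $[0,r]$, and its slope is at most $K$. It is locally constant outside the set $E_k$ of Lemma 2.5. Hence $|E_k|\ge(2c/K)|S|$.

Shift $\theta_k$ so that $|\theta_k|<\pi/2$ on $E_k$. Let $\nu_x$, $x\in S$, be the Young measure of a subsequence of $w_k$, tested against functions that vanish at infinity. Its mass, integrated over $S$, is at least $(2c/K)|S|$.

For $\chi\in C_c^\infty(0,\infty)$, the field $\int\chi(\xi)Q_\xi\,d\xi$ vanishes as $|w|\to\infty$. The div–curl lemma gives (2.10) for countably many such fields, at a.e. $x$. By density and continuity, (2.10) holds for all $Q_\xi,\overline{Q_\xi}$ with $\xi>0$.

By Lemma 2.4, $\nu_x$ is a unit point mass on a set of measure at least $(2c/K)|S|$. On that set $\tilde\nu_x$ is a point mass too. For small $r$ this contradicts the choice of the origin. Thus a subsequence of $u_k$ converges a.e. The claim about $\rho_k$ and property (E1) follow from $q_k\beta_k\to0$.

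**Step 3.** We prove (E2). Let $u_1\ge2c>0$ on a disc, and let $S$ be a smaller closed disc. Apply the weak maximal inequality on horizontal lines to $\partial_1\varphi_k-\partial_1\varphi$. It gives $|S\setminus E_k|\to0$. By Lemma 2.5, after a shift, $\theta_k\to\arctan(u_2/u_1)$ in measure on $S$.

For small $\delta>0$, use (2.7) with
$$
H^\delta=\frac1\delta\int_\delta^{2\delta}\xi^{-2}F_\xi\cos\xi\theta\,d\xi .
$$
Here $\partial_l(a+B)$ is the average of $(F_\xi+F_\xi')\cos\xi\theta$, and $b_\theta$ is the average of $\xi^{-1}(F_\xi''-\xi^2F_\xi)\sin\xi\theta$. The two amplitudes are $q^\xi(1+O(\xi))$ and $q^{\xi+2}O(1)$, where the last factors have bounded $\xi$-derivatives.

If $\delta|\theta|\le\pi/4$, the first average is nonnegative and the second is $O(\delta|\theta|q^2)$. Otherwise, integration by parts in $\xi$ bounds them by $C/(\delta|\theta|)$ and $Cq^2/(\delta|\theta|)$. By (2.4), the right side of (2.7) is therefore at least $-\eta_\delta(\theta_k)\mathcal D_k$, where
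$$\eta_\delta(\theta)=C\min\{\delta|\theta|,(\delta|\theta|)^{-1}\}.$$

Along a subsequence, the images of $\mathcal D_k\,dx$ under $\theta_k$ converge vaguely to a finite measure $\mathfrak p$ on $\mathbb R$. For test functions $0\le\zeta\le1$ supported in $S$ we obtain
$$
-\int Q[H^\delta]\cdot\nabla\zeta\,dx\ge-\int\eta_\delta\,d\mathfrak p .
$$
The right side tends to $0$ as $\delta\to0$, by dominated convergence.

By (2.8), $\xi^{-1}F_\xi'=\varrho+\xi y+O(\xi^2)$, where $y'+M^2y=1-M^2$. The function $l-1-\Lambda(\varrho)$ solves the same equation, so it differs from $y$ by a multiple of $\varrho$. Hence $Q[H^\delta]=Q_*+c_\delta\varrho u+O(\delta)$ on $S$, with $c_\delta$ constant. Now (E1) gives (E2).

**Step 4.** Let $\mathfrak m$ be a weak limit of the measures $\mathcal D_k\,dx$. For $\mathcal H^1$-a.e. $z$ we have $\mathfrak m(\overline{B_r(z)})=O(r)$. If such a point is an approximate jump point, a diagonal sequence of blow-ups at $z$ satisfies Condition 2.2 and converges to the two-state flow.

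By (E1) and $u=\nabla\varphi$, the two states have the same mass flux and the same tangential velocity. If this flux is nonzero, Step 3 applies. By (2.6), the normal velocity decreases in the direction of the flow, so the density increases. This proves (E3). ∎

## 3. Transonic solutions in a de Laval nozzle

### 3.1. Preliminary

Put $\rho_*=\varrho(c_*)$ and $j_*=\rho_*c_*$. For $0<j<j_*$, the equation $\varrho(q)q=j$ has two roots $q_{\rm sub}(j)<c_*<q_{\rm sup}(j)$. Both $j/\rho_*$ and $c_*$ lie strictly between them.

Given a flux $J$, write $j_\pm=J/A_\pm$ and define
$$
\Psi_0(q)=q\big(\ln q-1-\Lambda(\varrho(q))\big),\qquad \Psi_0(0)=0,
$$
$$
E_-(J)=A_-\Psi(j_-/\rho_*,0;j_-),\qquad E_+(J)=A_+\Psi(c_*,0;j_+).
$$
For $0<J\le j_*A_0$, property (2.6) gives
$$
A_\pm\Psi_0(q_{\rm sup}(j_\pm))<E_\pm(J)<A_\pm\Psi_0(q_{\rm sub}(j_\pm)). \tag{3.1}
$$
As $J\to0$,
$$
E_-(J)\to0,\qquad E_+(J)\to A_+c_*(\ln c_*-1)<0,\qquad \Psi_0(q_{\rm sup}(j_+))\to\Psi_0(1)=-1. \tag{3.2}
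$$

### 3.2. Restatement of Theorem 1.1

**Definition 3.1.** A *nozzle flow* is an entropy solution in $\Omega$ that satisfies the slip condition
$$\int_\Omega\varrho u\cdot\nabla\chi\,dx=0\qquad\text{for all }\chi\in C_c^\infty(\mathbb R^2).$$
Its *mass flux* $J=\int_{f_1}^{f_2}\varrho u_1\,dx_2$ is the same for a.e. $x_1$, and $J\le j_*A_0$.

A nozzle flow with $J>0$ is *subsonic at $\pm\infty$* if
$$
\lim_{X\to\infty}\frac1X\int_{\Omega\cap\{0<\pm x_1<X\}}\big|u-q_{\rm sub}(j_\pm)\mathbf e_1\big|\,dx=0 .
$$
It is *supersonic at $\pm\infty$* if this holds with $q_{\rm sup}$. It is *choked* if it is subsonic at $-\infty$ and supersonic at $+\infty$.

**Theorem 3.2.** *Let $1<\gamma<2$, and let $\Omega$ be any de Laval nozzle (1.2). There is $J^*\in(0,j_*A_0]$ with the following properties.*

1. *There is a choked nozzle flow with flux $J^*$.*
2. *For each $J\in(0,J^*)$ there is a nozzle flow with flux $J$ that is subsonic at both ends.*
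3. *There are $X_i\to\infty$ and nozzle flows $u^i$, subsonic at both ends, that converge in $L^1_{\rm loc}$ to a choked flow. If $j_+A_+$ is the flux of that limit, then, in $L^1_{\rm loc}$ of the rescaled outlet duct,*
$$
u^i(X_ix_1,x_2)\longrightarrow\begin{cases}q_{\rm sup}(j_+)\,\mathbf e_1,&0<x_1<1,\\ q_{\rm sub}(j_+)\,\mathbf e_1,&x_1>1.\end{cases}
$$

*Each of these flows is a strong limit of classical solutions of (2.2).*

**Remark 3.3.** Part 2 realizes every receiver pressure strictly between the stagnation pressure and the pressure of the state $q_{\rm sub}(J^*/A_+)$. In potential flow the receiver pressure does not locate a normal shock [BF]. For part 3 we therefore prescribe a potential difference instead.

## 4. Proof of Theorem 3.2

### 4.1. The viscous boundary value problem

Mollify the walls at scale $\sqrt\varepsilon$, move them slightly outward, and enlarge $R$ once. This gives smooth functions $f_1^\varepsilon\le f_1$ and $f_2^\varepsilon\ge f_2$. They converge uniformly to $f_1,f_2$ and agree with them for $|x_1|\ge R$. Their first derivatives are $O(1)$ and their second derivatives are $O(\varepsilon^{-1/2})$.

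Let
$$\Omega_\varepsilon=\{|x_1|<\varepsilon^{-1/2},\ f_1^\varepsilon<x_2<f_2^\varepsilon\},$$
with entrance $\Gamma_{\rm en}$, exit $\Gamma_{\rm ex}$ and walls $\Gamma_w$. Let $\Theta$ interpolate the two inclinations $\arctan(f_i^\varepsilon)'$ linearly in $x_2$. Then $\Theta=0$ for $|x_1|\ge R$, and $\varepsilon\int|\nabla\Theta|^2\le C$.

We solve (2.2) with the conditions
$$
\varphi=\text{const},\ \ \rho=\rho_*\ \text{ on }\Gamma_{\rm en},\qquad u\cdot\mathbf n=0\ \text{ on }\Gamma_w,\qquad u_1=q_{\rm ex}\ \text{ on }\Gamma_{\rm ex}, \tag{4.1}
$$
where $q_{\rm ex}$ is a constant. Put $P_X=(X,f_1(X))$ for $X\ge R$. A *control* $\mathcal P(\varphi)$ is either the flux $J=\rho_*\int_{\Gamma_{\rm en}}\partial_1\varphi$, or the difference $\varphi(P_X)-\varphi(P_R)$ for a fixed $X>R$.

**Proposition 4.1.** *There is $K=K(\Omega,\gamma)$ with the following property. Fix a control $\mathcal P$ and $p\in(0,\infty]$. For small $\varepsilon$, problem (2.2), (4.1) has a solution $(\varphi,\rho)\in C^2\times C^1(\overline{\Omega_\varepsilon})$ such that:*

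- **(a)** *$0<q\le K$, $0<\rho<1$ and $0<q_{\rm ex}\le c_*$;*
- **(b)** *$\theta=\Theta$ on $\Gamma_{\rm en}\cup\Gamma_w$, and $|\theta|<\pi/2$ on $\Gamma_{\rm ex}$;*
- **(c)** *every streamline runs from $\Gamma_{\rm en}$ to $\Gamma_{\rm ex}$;*
- **(d)** *$\mathcal P(\varphi)\le p$, with equality unless $q_{\rm ex}=c_*$.*

*Proof.* At the four corners the walls are flat and meet the ends at right angles. Even reflection removes these corners, so standard elliptic estimates [GT] apply up to the boundary.

**Step 1.** For a bounded field $\mathbf b$ with $|\mathbf b|\le K/\varepsilon$, consider
$$
\Delta\phi=\mathbf b\cdot\nabla\phi,\qquad \phi=0\text{ on }\Gamma_{\rm en},\quad \partial_{\mathbf n}\phi=0\text{ on }\Gamma_w,\quad \partial_1\phi=1\text{ on }\Gamma_{\rm ex}.
$$
The maximum principle and the Fredholm alternative give a unique solution, which lies in $W^{2,r}$ for all $r<\infty$. By weak-$*$ compactness of the drifts, these solutions form a compact subset of $C^1$. Their Laplacians are uniformly bounded, so their gradients share a log-Lipschitz modulus. Also $\phi\ge0$, and $\partial_1\phi>0$ on $\Gamma_{\rm en}$ by Hopf's lemma.

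The function $W=\partial_1\phi-i\partial_2\phi$ satisfies $|\bar\partial W|\le C|W|$. By the similarity principle [Ve], $W=e^\omega V$, where $\omega$ and $V$ are continuous on $\overline{\Omega_\varepsilon}$, $V$ is holomorphic, and $\operatorname{Im}\omega=-\Theta$ on the boundary. So $V$ is real on $\Gamma_w$, and $\operatorname{Re}V\ge c>0$ on both ends.

The boundary values of $V$ miss the two unbounded quadrants $\{\operatorname{Re}<c,\ \pm\operatorname{Im}>0\}$. By the open mapping theorem, $\operatorname{Re}V\ge c$ everywhere. Hence $\nabla\phi\ne0$, and its angle $\theta_\phi=-\operatorname{Im}\omega-\arg V$ satisfies (b). By compactness, the functions $\theta_\phi$ share a log-Lipschitz modulus, and $|\theta_\phi|\le\theta_0<\pi/2$ on $\Gamma_{\rm ex}$.

**Step 2.** Let $\mathcal I$ be the set of continuous pairs $(\theta,q)$ such that $0\le q\le K$, $\theta$ has the modulus just found, $\theta=\Theta$ on $\Gamma_{\rm en}\cup\Gamma_w$, and $|\theta|\le\theta_0$ on $\Gamma_{\rm ex}$. This set is closed and convex.

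For $(\theta,q)\in\mathcal I$, the unit field $\mathbf e=(\cos\theta,\sin\theta)$ has unique integral curves by Osgood's theorem. It is tangent to the walls and transversal to the ends. Since it has no zeros, the Poincaré–Bendixson theorem shows that every curve runs from $\Gamma_{\rm en}$ to $\Gamma_{\rm ex}$. Along these curves solve
$$
\mathbf e\cdot\nabla\rho=-g\rho,\qquad g=\frac{q(q^2+\rho^{\gamma-1}-1)}{\varepsilon(1+q^2)},\qquad \rho=\rho_*\text{ on }\Gamma_{\rm en}.
$$
We have $|g|\le K/\varepsilon$ for $0\le\rho\le1$, and $g\ge0$ at $\rho=1$. Thus $0<\rho<1$. The function $\rho$ is continuous and depends continuously on $(\theta,q)$.

Solve the problem of Step 1 with $\mathbf b=g\mathbf e$, and put
$$
\varphi=q_{\rm ex}\phi,\qquad q_{\rm ex}=\min\Big\{c_*,\ \frac p{\mathcal P(\phi)},\ \frac K{\max|\nabla\phi|}\Big\}. \tag{4.2}
$$
Here $\mathcal P(\phi)>0$ by Step 1. The map $(\theta,q)\mapsto(\theta_\phi,|\nabla\varphi|)$ is continuous and compact on $\mathcal I$. By Schauder's theorem it has a fixed point.

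A log-Lipschitz field has a Hölder continuous flow, so $\rho$ is Hölder continuous at the fixed point. Then $\varphi\in C^{2,\alpha}$ and $\rho\in C^1$, and (2.2) holds classically.

**Step 3.** It remains to show that the last entry in (4.2) is inactive. In the variable $x/\varepsilon$, the function $v=e^{-\varphi/\varepsilon}\in(0,1]$ solves
$$
\Delta v=\frac{q^2(2-\rho^{\gamma-1})}{1+q^2}\,v .
$$
The coefficient lies in $[0,2]$. The boundary conditions are $v=1$ at the entrance, $\partial_{\mathbf n}v=0$ on the walls, and $\partial_1v+q_{\rm ex}v=0$ at the exit. The rescaled walls have uniformly bounded curvature.

Local estimates give $|\nabla v|\le C$, so $v\ge\frac12$ within a fixed distance of the entrance. Elsewhere, Harnack's inequality up to the boundary and the same estimates give $|\nabla v|\le Cv$. Hence $q=|\nabla v|/v\le K_0$, with $K_0$ independent of $K$ and $\varepsilon$. Take $K=K_0+1$. ∎

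We call a solution with properties (a)–(c) a *viscous flow*. We normalize $\varphi(P_R)=0$, and $\psi=0$ on the lower wall. By (c), $0\le\psi\le J$, the map $\varphi+i\psi$ is injective, and
$$
\min_{x_1=X}\varphi\ \text{ and }\ \max_{x_1=X}\varphi\ \text{ are nondecreasing in }X. \tag{4.3}
$$

### 4.2. Uniform estimates

**Lemma 4.2.** *Every viscous flow satisfies $\int_{\Omega_\varepsilon}\mathcal D\le C$ and*
$$
\int_{\Gamma_{\rm en}}\mathcal Q_1\ge E_-(J),\qquad \int_{\Gamma_{\rm ex}}\mathcal Q_1\le A_+\Psi(q_{\rm ex},0;j_+),\qquad |\mathcal Q\cdot\mathbf n|\,ds=|\Theta|\,d\varphi\ \text{ on }\Gamma_w. \tag{4.4}
$$

*Proof.* On $\Gamma_{\rm en}$, $\mathcal Q_1=u_1(\ln u_1-1-\Lambda(\rho_*))$. This is convex in $u_1$, whose mean is $j_-/\rho_*$. On $\Gamma_{\rm ex}$, (2.5) gives
$$
\mathcal Q_1\le q_{\rm ex}\big(\ln q_{\rm ex}-1-\Lambda(\rho)\big). \tag{4.5}
$$
The right side is concave in $\rho$, whose mean is $j_+/q_{\rm ex}$. Jensen's inequality and (b) prove (4.4). Integrating (2.3) gives $\int D\le C$.

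By (2.1) and (2.4),
$$
|\nabla l|^2+|\nabla\theta|^2+2\nabla l\wedge\nabla\theta=q^{-2}(\operatorname{div}u)^2\le CD/\varepsilon .
$$
Since $\theta$ vanishes at both ends of $\Gamma_{\rm ex}$,
$$
\int_{\Omega_\varepsilon}\nabla l\wedge\nabla(\theta-\Theta)=\int_{\Gamma_{\rm ex}}\ln\frac{q_{\rm ex}}{\cos\theta}\,d\theta=0 .
$$
Young's inequality and $\varepsilon\int|\nabla\Theta|^2\le C$ complete the proof. ∎

Let $\mathcal V$ be the set of limits in $W^{1,1}_{\rm loc}(\overline\Omega)$ of viscous flows with $\varepsilon\to0$. By Proposition 2.3, every such sequence has a convergent subsequence. Its limit is a nozzle flow, and the fluxes converge. A diagonal argument shows that $\mathcal V$ is compact.

Let $\mathcal V_*\subset\mathcal V$ consist of the limits of viscous flows with $q_{\rm ex}=c_*$. It is nonempty, by Proposition 4.1 with $p=\infty$.

### 4.3. Positivity of the mass flux

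**Lemma 4.3.** *If $\varphi\in\mathcal V$ has $J=0$, then $\varphi\equiv0$. Every $\varphi\in\mathcal V_*$ has $J>0$.*

*Proof.* Let $\varphi_k\to\varphi$ be viscous flows with $J_k\to0$. Then $\psi_k\to0$, so $\varrho u=0$ and $q\in\{0,1\}$ a.e.

Fix $R'\ge R$, and let $t_0$ be the minimum of $\varphi$ on $\mathcal N=\overline\Omega\cap\{|x_1|\le R'\}$. Suppose that the maximum exceeds $t_0+\delta$. Let $I=(t_0+\delta/2,t_0+\delta)$. Let $\zeta$ equal $1$ to the left of $I$, equal $0$ to its right, and be linear on $I$. For large $k$, $\zeta(\varphi_k)=1$ on $\Gamma_{\rm en}$.

Test (2.3) with $\zeta(\varphi_k)$. Omitting the index $k$, we get
$$
0\le\frac2\delta\int_{\{\varphi\in I\}}q^2(l-1-\Lambda)\,dx+\int_{\Gamma_{\rm ex}}\zeta\mathcal Q_1-\int_{\Gamma_{\rm en}}\mathcal Q_1+\int_{\Gamma_w}\zeta\,\mathcal Q\cdot\mathbf n. \tag{4.6}
$$
Since $\Lambda(0)=0$, we have $-\Lambda\le\frac12+C\rho$. By (4.5), the exit term is at most $CJ_k$. The entrance term is at most $-E_-(J_k)=o(1)$. Along the curved parts of the walls, $\varphi_k$ increases and is at least $t_0-o(1)$. So the wall term is at most $C\delta+o(1)$.

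For the first term we use
$$
q^2(l-1-\Lambda)\le-\tfrac12q^2+C\rho q^2+Cq|\beta| .
$$
The Jacobian of $(\varphi,\psi)$ is $\rho q^2$, so $\int_{\{\varphi\in I\}}\rho q^2\le J_k|I|$. By (2.4), $\int q|\beta|\le C(\varepsilon|\Omega_\varepsilon|)^{1/2}\to0$.

Each value in $I$ is taken by $\varphi_k$ in $\mathcal N$. Along the corresponding level curve, $\psi_k$ is strictly monotone. Hence that curve either joins the two walls or leaves $\{|x_1|<R'+1\}$. In both cases its length in this set is at least some $c_0>0$ independent of $k$ and $\delta$. On this set $q_k^2-q_k\to0$ in $L^1$. The coarea formula now gives
$$\int_{\{\varphi_k\in I\}}q_k^2\ge c_0|I|-o(1).$$

Thus (4.6) yields $0\le-c_0/2+C\delta$, which fails for small $\delta$. So $\varphi$ is constant on every $\mathcal N$, and $\varphi\equiv0$.

It follows that $\int_{\Gamma_w}|\mathcal Q\cdot\mathbf n|\to0$. If $q_{\rm ex}=c_*$, then $0\le\int D\le E_+(J_k)-E_-(J_k)+o(1)$. This contradicts (3.2). ∎

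### 4.4. The far fields

Let $\varphi\in\mathcal V$ have $J>0$. By the Cauchy–Schwarz inequality, $\int\varrho q^2\,dx_2\ge cJ^2$ on a.e. cross-section. Testing (1.1) with $\varphi$ between two cross-sections then shows that $\varphi\to\pm\infty$ as $x_1\to\pm\infty$. We may therefore define the *entropy flux* $\mathcal G$, a distribution on $\mathbb R$, by
$$
\int\zeta(t)\,\mathcal G(t)\,dt=\int_\Omega\zeta(\varphi)\,q\Psi_0(q)\,dx .
$$
By (4.3), $\mathcal G$ depends continuously on $\varphi\in\mathcal V\cap\{J>0\}$. Let $t_-$ and $t_+$ be the minimum and maximum of $\varphi$ on $\{|x_1|\le R\}$.

**Lemma 4.4.** *The flux $\mathcal G$ is nondecreasing on $(-\infty,t_-)$ and on $(t_+,\infty)$. Moreover,*
$$
\mathcal G\ge E_-(J)\ \text{ for }t<t_-,\qquad E_-(J)-C(t_+-t_-)\le\mathcal G\le C\ \text{ for }t>t_+. \tag{4.7}
$$
*If $\varphi\in\mathcal V_*$, then $\mathcal G\le E_+(J)$ for $t>t_+$.*

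*Proof.* Let $\varphi_k\to\varphi$ be viscous flows, and let $t$ range over a bounded interval. By (4.3), for large $k$ the level sets $\{\varphi_k=t\}$ lie in a fixed bounded set and separate the entrance from the exit. Let $\mathcal G_k(t)$ be the flux of $\mathcal Q$ through this level set. By the coarea formula and Proposition 2.3, $\mathcal G_k\to\mathcal G$ in distributions.

Integrate (2.3) over $\{\varphi_k<t\}$, over $\{t<\varphi_k<t'\}$, and over $\{\varphi_k>t\}$, and use (4.4). The walls contribute only where $\varphi_k\in[t_--o(1),t_++o(1)]$. All the claims follow. ∎

The next lemma converts compactness into asymptotic behavior by scaling, an idea of Chen and Frid [CFr].

**Lemma 4.5.** *Let $\varphi^i\in\mathcal V$ have fluxes $J^i>0$ with $J^i\to J\ge0$, and let $X_i\to\infty$. Along a subsequence,*
$$u^i(X_ix_1,x_2)\to U(x_1)\mathbf e_1\quad\text{in }L^1_{\rm loc}\text{ of the rescaled outlet duct},$$
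*where $0\le U\le1$ and $\varrho(U)U=j_+$. Put $\Phi(x_1)=\int_0^{x_1}U$. For $\zeta\in C_c^\infty(0,\sup\Phi)$,*
$$
\int\zeta(t)\,\mathcal G^i(X_it)\,dt\longrightarrow A_+\int_0^\infty\zeta(\Phi)\,U\,\Psi_0(U)\,dx_1. \tag{4.8}
$$
*The analogous statements hold in the inlet duct.*

*Proof.* Choose a viscous flow, with $\varepsilon^{-1/2}>iX_i$, whose velocity is within $1/i$ of $u^i$ in $L^1(\Omega\cap\{|x_1|<iX_i\})$. For $x_1>R$, extend it to all $x_2$ by repeated even reflection of $(\varphi,\rho)$. The extension solves (2.2). The map $\varphi+i\psi$ stays injective, since different copies of the duct have adjacent ranges of $\psi$.

Now rescale by $X_i$. A fixed rectangle meets $O(X_i)$ copies of the duct, and each contributes $O(1/X_i)$ to $\int\mathcal D$. So Condition 2.2 holds on each rectangle compactly contained in $\{x_1>0\}$, and the velocities converge strongly along a subsequence.

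The rescaled potentials are periodic in $x_2$ with period $2A_+/X_i$. Their limit is therefore a function $\Phi(x_1)$, and it is nondecreasing by (4.3). The identity for the mass flux passes to the limit. Finally, the left side of (4.8) equals $X_i^{-1}\int\zeta(\varphi^i/X_i)\,q\Psi_0(q)\,dx$. By (4.3), the integrand is supported where $x_1\le CX_i$, and (4.8) follows. ∎

**Corollary 4.6.** *Every $\varphi\in\mathcal V$ with $J>0$ is subsonic at $-\infty$, and is either subsonic or supersonic at $+\infty$. It is choked if and only if*
$$
\mathcal G\le A_+\Psi_0(q_{\rm sup}(j_+))\quad\text{on }(t_+,\infty). \tag{4.9}
$$
*Every $\varphi\in\mathcal V_*$ is choked.*

*Proof.* Apply Lemma 4.5 with $\varphi^i=\varphi$. The limit $U$ takes only the values $q_{\rm sub}(j_\pm)$ and $q_{\rm sup}(j_\pm)$. By Lemma 4.4, the limits $\mathcal G(\pm\infty)$ exist and are finite. So (4.8) gives
$$A_\pm\Psi_0(U)=\mathcal G(\pm\infty)\quad\text{a.e.}$$
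By (3.1), $U$ is constant and does not depend on the sequence $X_i$. This proves the convergence required in Definition 3.1.

Upstream, the bound $\mathcal G(-\infty)\ge E_-(J)$ and (3.1) exclude the supersonic root. Criterion (4.9) follows from the monotonicity of $\mathcal G$. For $\varphi\in\mathcal V_*$, the bound $\mathcal G(+\infty)\le E_+(J)$ and (3.1) exclude the subsonic root downstream. ∎

### 4.5. Completion of the proof

**Step 1.** *The choked flow.* Let $\mathcal C$ be the set of choked flows in $\mathcal V$. It contains $\mathcal V_*$, so it is nonempty. Define
$$J^*=\inf_{\mathcal C}J ,$$
and let $\varphi^i\to\varphi\in\mathcal V$ be a minimizing sequence.

Suppose $J^*=0$. Then $\varphi\equiv0$ by Lemma 4.3, so $t_+^i-t_-^i\to0$. By (4.7) and (4.9),
$$E_-(J^i)-o(1)\le A_+\Psi_0\big(q_{\rm sup}(J^i/A_+)\big).$$
By (3.2), this says $0\le-A_+$ in the limit. Hence $J^*>0$. Inequality (4.9) passes to the limit, so $\varphi$ is choked and has flux $J^*$. This proves part 1.

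**Step 2.** *Smaller fluxes.* Let $0<p<J^*$, and apply Proposition 4.1 with the flux as control. If $q_{\rm ex}=c_*$ along some sequence $\varepsilon\to0$, we would obtain a choked flow with flux at most $p$. This is impossible. So the flux equals $p$ for all small $\varepsilon$.

Any limit has flux $p<J^*$ and is not choked. By Corollary 4.6, it is subsonic at both ends. This proves part 2.

**Step 3.** *Flows with a transonic shock.* Let $X_i\to\infty$. Use the control $\varphi(P_{X_i})-\varphi(P_R)$ with $p=c_*X_i$, and let $\varepsilon\to0$. We obtain $\varphi^i\in\mathcal V$ such that
$$\varphi^i(P_{X_i})\le c_*X_i,\quad\text{with equality unless }\varphi^i\in\mathcal V_*.$$
In either case $J^i>0$, by Lemma 4.3. Pass to a subsequence along which $\varphi^i\to\varphi\in\mathcal V$, $J^i\to J$, and Lemma 4.5 applies. Then $\Phi(1)\le c_*$.

Suppose that infinitely many $\varphi^i$ are choked. Then $J\ge J^*$, and (4.8) and (4.9) give $U\equiv q_{\rm sup}(j_+)>c_*$. This contradicts $\Phi(1)\le c_*$. So $\varphi^i$ is subsonic at both ends for large $i$, and $\Phi(1)=c_*$.

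Suppose next that $J=0$. Then $\varphi\equiv0$, and (4.7) gives $\mathcal G^i\ge-o(1)$ on $(t_+^i,\infty)$. But $U\in\{0,1\}$, so the right side of (4.8) equals $-A_+\int\zeta$. This is a contradiction, and hence $J>0$.

By (4.8) and Lemma 4.4, $\Psi_0(U)$ is nondecreasing. By (3.1), there is $\sigma\in[0,\infty]$ such that
$$U=q_{\rm sup}(j_+)\ \text{ on }(0,\sigma),\qquad U=q_{\rm sub}(j_+)\ \text{ on }(\sigma,\infty).$$
Since $\int_0^1U=c_*$, we have $0<\sigma<1$.

Finally, take $\zeta\ge0$ supported in $(0,\Phi(\sigma))$ in (4.8). Together with the monotonicity of $\mathcal G^i$, this shows that $\varphi$ satisfies (4.9). So $\varphi$ is choked. Replacing $X_i$ by $\sigma X_i$ proves part 3. ∎
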